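\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ret}{ret}
\title{Joinings of logarithmic cocycles over IETs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a Ratner-type rigidity theorem for the infinite measure preserving skew-products given by cocycles with logarithmic singularities over almost every interval exchange transformation. Every ergodic joining of two such skew-products is lifted from a joining of the bases, over which the two cocycles are proportional up to a coboundary. In particular, the skew-product determines both its base and, up to a scalar, the cohomology class of its cocycle. The theorem covers all zero-mean cocycles with non-trivial singularities in genus at most three, and all those outside a hyperplane in any genus. We also prove the corresponding result for $\R$-extensions of typical minimal locally Hamiltonian flows.
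\end{abstract}

\section{Introduction}
The subject of this paper is the isomorphism problem for \emph{skew-products} over interval exchange transformations (IETs). Given an IET $T$ of $I=[0,1)$ and an integrable \emph{cocycle} $\vp:I\to\R$, the map
\[
T_\vp(x,t)=(Tx,\,t+\vp(x))
\]
preserves the infinite Lebesgue measure $m$ of $I\times\R$ and commutes with the vertical translations $V_s(x,t)=(x,t+s)$. Its iterates are governed by the Birkhoff sums $S_n\vp=\sum_{0\le i<n}\vp\circ T^i$ and $S_{-n}\vp=-S_n\vp\circ T^{-n}$. Over an ergodic $T$, it is conservative exactly when $\vp$ has zero mean \cite{At}.

Most work on these maps asks whether they are ergodic. We ask how much $T_\vp$, as an abstract measure preserving system, remembers of $T$ and $\vp$. There is no evident way to recover the base, since every set pulled back from $I$ has measure $0$ or $\infty$. Over a rotation one can use eigenfunctions: Aaronson, Lema\'nczyk, Mauduit and Nakada \cite[Proposition 1.1]{ALMN} showed that every map commuting with an ergodic $T_\vp$ is then fibred. Over a Bernoulli shift even the fibre group is forgotten \cite[Proposition 2.5]{ALV}. Typical IETs of higher genus are weakly mixing \cite{AF}, so eigenfunctions are not available. We show that logarithmic singularities can take their place.

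\subsection{Joinings of cocycles with logarithmic singularities}
Cocycles with logarithmic singularities (Definition \ref{def:log}) come from Poincar\'e maps of extensions of area-preserving surface flows. Over typical rotations, ergodicity was proved by Fr\k{a}czek and Lema\'nczyk \cite{FrL} for a symmetric singularity and by Fayad and Lema\'nczyk \cite{FaL} for an asymmetric one. Over typical IETs, Fr\k{a}czek and Ulcigrai \cite{FU} proved it for a finite-codimension space of \emph{corrected} cocycles. Berk, Trujillo and Ulcigrai \cite{BTU}, whose paper is our starting point, proved it for odd cocycles over symmetric IETs (see also \cite{BFT}). The proofs in \cite{FU,BTU} rely on tightness of Birkhoff sums along rigidity times. For a general cocycle the sums grow like a power of time, and we measure this by the \emph{deviation exponent}
\[
\theta(\vp)=\inf\Big\{\theta>0:\ \Leb\big\{\max_{|n|\le N}|S_n\vp|>N^\theta\big\}\to0\text{ as }N\to\infty\Big\}.
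\]
Let $1>\theta_2>\dots>\theta_g>0$ be the positive Kontsevich--Zorich exponents of the Rauzy class of $T$, where $g$ is its genus, and put $\theta_i=0$ for $i>g$. For almost every $T$, each zero-mean logarithmic cocycle has $\theta(\vp)\in\{\theta_2,\dots,\theta_g,0\}$ (Lemma \ref{lem:dev}). Our hypothesis will be
\begin{equation}\tag{$\star$}\label{star}
\theta(\vp)=\theta_2\qquad\text{or}\qquad\theta(\vp)<\tfrac12 .
\end{equation}
It holds in each of the following cases (Remark \ref{rk:star}):
\begin{itemize}
\item for all cocycles, if $g\le3$;
\item for all cocycles outside a hyperplane, in any genus;
\item for the odd cocycles of \cite{BTU}, in any genus.
\end{itemize}

A \emph{joining} of two measure preserving systems is an invariant measure on their product whose marginals are finite positive multiples of the given measures.

\begin{theorem}[Joinings of logarithmic cocycles]\label{thm:main}
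There is a set $\cT$ of IETs, of full measure for every irreducible permutation, with the following property. Let $T,\tilde T\in\cT$, and let $\vp,\tilde\vp$ be zero-mean cocycles over them with non-trivial logarithmic singularities, symmetric or not. Then $T_\vp$ and $\tilde T_{\tilde\vp}$ are ergodic. If $\vp$ satisfies \eqref{star}, then for every ergodic joining $\nu$ of $T_\vp$ and $\tilde T_{\tilde\vp}$ there are $c\neq0$, an ergodic joining $\rho$ of $T$ and $\tilde T$, and a measurable function $u$ such that
\begin{equation}\label{eq:coh}
\tilde\vp(\tilde x)-c\,\vp(x)=u(Tx,\tilde T\tilde x)-u(x,\tilde x)\qquad\rho\text{-a.e.},
\end{equation}
and $\nu$ is the image of $\rho\times\Leb$ under $(x,\tilde x,t)\mapsto\big((x,t),(\tilde x,\,ct+u(x,\tilde x))\big)$.
\end{theorem}
Conversely, every such triple $(c,\rho,u)$ defines a joining. The ergodicity assertion is a by-product of the proof. It contains Theorem 1.1 of \cite{BTU}, and it allows us to apply the classification to graphs of maps.

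\begin{corollary}[Isomorphism rigidity]\label{cor:iso}
Let $T,\tilde T,\vp,\tilde\vp$ be as in Theorem \ref{thm:main}, with $\vp$ satisfying \eqref{star}.
\begin{enumerate}
\item Suppose that a measurable map $\Psi$ sends $m$ to a finite multiple of $m$ and satisfies $\Psi\circ T_\vp=\tilde T_{\tilde\vp}\circ\Psi$. Then
\[
\Psi(x,t)=(Wx,\,ct+u(x))\quad\text{a.e.},
\]
where $c\ne0$ and $W$ is a factor map from $T$ to $\tilde T$. Thus the skew-products are isomorphic, up to scaling of the measure, if and only if $\tilde\vp\circ W$ is cohomologous to a non-zero multiple of $\vp$ for some isomorphism $W$ of the bases.
\item For each $T\in\cT$ and almost every $\tilde T$, no two such skew-products have a joining.
\end{enumerate}
\end{corollary}

The model for these statements is Ratner's theorem on joinings of horocycle flows \cite{Ra}. It was extended to infinite measure by Mohammadi and Oh \cite{MO} for geometrically finite manifolds, and by Pan \cite{Pan} for abelian covers. Both extensions use the homogeneous structure. We know of no earlier result of this kind over IETs of higher genus.

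Two questions are left open. We do not treat the exponents $\frac12\le\theta(\vp)<\theta_2$, which can occur only for $g\ge4$. Nor do we determine which joinings $\rho$ of the bases admit a solution of \eqref{eq:coh}.

\subsection{Joinings of extensions of locally Hamiltonian flows}
Let $(\phi_s)$ be a smooth minimal area-preserving flow on a closed surface $M$ of genus $g\ge2$, all of whose fixed points are non-degenerate saddles. A smooth function $f:M\to\R$ defines the flow
\[
\Phi^f_s(p,t)=\Big(\phi_s p,\ t+\int_0^sf(\phi_vp)\,dv\Big)
\]
on $M\times\R$. As in \cite{BTU,FU}, \emph{typical} refers to the Katok fundamental class. We say that $f$ satisfies \eqref{star} if the cocycle it induces on a Poincar\'e section does. This is automatic for $g\le3$. In any genus it holds off the kernel of the second invariant distribution of \cite{Fo,FU}.

\begin{theorem}\label{thm:flows}
Let $(\phi_s)$ and $(\tilde\phi_s)$ be typical flows as above. Let $f,\tilde f$ be smooth zero-mean observables, each non-zero at some saddle. Then both extensions are ergodic. If $f$ satisfies \eqref{star}, then for every ergodic joining of the extensions there are $a\in\R$ and $c\ne0$ such that the joining is invariant under $V_s\times(V_{cs}\circ\tilde\Phi^{\tilde f}_{as})$ for all $s$. In particular, every isomorphism $\Psi$ between the extensions satisfies
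\[
\Psi\circ V_s=V_{cs}\circ\tilde\Phi^{\tilde f}_{as}\circ\Psi .
\]
\end{theorem}
So the flow alone determines the $\R^2$-action that it generates together with the vertical translations. The parameter $a$ cannot be dispensed with (Remark \ref{rk:a}).

\subsection{Outline of the proof}
As in Ratner's argument, the goal is to show that a joining has an extra invariance. Two nearby points of the base $I^2$ follow parallel orbits for a while, and their Birkhoff sums slowly drift apart. For symmetric singularities, points at distance $2^{-j}$ drift by a bounded, non-negligible amount at times of order $2^j$ (\S\ref{sec:shear}). This gives an extra invariance if two things happen \emph{at the same scale} $j$:
\begin{enumerate}
\item the joining \emph{branches}, that is, it supplies many pairs of points at distance about $2^{-j}$;
\item orbits \emph{return} to a given set of finite measure at times of order $2^j$.
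\end{enumerate}
In finite measure the second condition always holds. Here returns may be polynomially rare, and the branching scales are dictated by an unknown measure.

We make the two sets of scales meet by counting them. The projection of a joining to the square $I^2$ has dimension at least one, so it branches on at least half of the scales. In \S\ref{sec:returns} we prove that, under \eqref{star}, returns occur on more than half of them. For $\theta(\vp)<\frac12$ this follows from the pigeonhole principle. For $\theta(\vp)=\theta_2$ we prove an \emph{upper} bound for the number of returns gained at each scale, using transversality in the length parameters. The bound matches the total number of returns, so almost no scale can be idle.

Several ingredients have a history. Chaika and Robertson \cite{CR} combined quantitative recurrence with density points to prove ergodicity for step cocycles (see also \cite{ABT}). The study of an invariant measure through its group of fibre translations follows Sarig \cite{Sa}. Lemma \ref{lem:dev} is a simple version of the corrections in \cite{MMY,FU}, and estimate \eqref{eq:der} is a variant of Ulcigrai's estimates \cite{U07,U11}. Lemma \ref{lem:few} adapts Kaufman's proof \cite{Ka} of Marstrand's projection theorem, and we apply it scale by scale as in \cite{HS}.

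\section{Preliminaries and reduction}
\subsection{Basic definitions}
\subsubsection{IETs and logarithmic cocycles}
An IET $T=(\pi,\lambda)$ exchanges $d\ge2$ intervals $I_\alpha=[l_\alpha,r_\alpha)$ of lengths $\lambda_\alpha$. Their orders before and after the exchange are given by an irreducible pair $\pi=(\pi_0,\pi_1)$. Let $\alpha_0\ne\alpha_1$ be the first letters in these two orders, so that $l_{\alpha_0}=0=T(l_{\alpha_1})$. We write $\mathsf d(x)$ for the distance from $x$ to the set of endpoints. A \emph{step function} is a function constant on each $I_\alpha$.

\begin{definition}[Logarithmic cocycles]\label{def:log}
We write $\vp\in\Log(T)$ if, on the interior of each $I_\alpha$,
\[
\vp(x)=C^+_\alpha\log(x-l_\alpha)+C_\alpha^-\log(r_\alpha-x)+g_\vp(x),
\]
where $g_\vp$ is $C^1$ and $|g_\vp'|\le C\,\mathsf d^{-1/2}$. Put $\mathrm{as}(\vp)=\sum_\alpha(C^+_\alpha-C_\alpha^-)$. The cocycle is \emph{symmetric} if $\mathrm{as}(\vp)=0$. Its singularities are \emph{non-trivial} if it is asymmetric, or $C^+_{\alpha_0}+C^+_{\alpha_1}\ne0$, or $C_\alpha^+\ne0$ for some $\alpha\notin\{\alpha_0,\alpha_1\}$.
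\end{definition}
This class contains the cocycles of \cite{BTU}. For symmetric cocycles, the non-triviality condition is theirs, written for a general permutation.

\subsubsection{Rauzy--Veech induction notation}
In each Rauzy diagram fix a closed path $\gamma_*$ which has a positive matrix and cannot overlap a shifted copy of itself (a \emph{neat} path, see \cite{AGY}). Select the steps of the induction which are immediately preceded and immediately followed by $\gamma_*$. We number them $k=0,1,\dots$ and call them \emph{levels}.

At level $k$, the inducing interval has length $1/Q_k$, and the induced IET has lengths $\lambda^k_\alpha$ and return times $q^k_\alpha$. The $d$ Rokhlin towers over its intervals partition $I$. A \emph{$k$-block} of type $\alpha$ is an orbit segment running from the base to the top of tower $\alpha$. Let $A_k(\alpha,\beta)$ be the number of $k$-blocks of type $\beta$ in a $(k+1)$-block of type $\alpha$, and let $A^{(k)}=A_{k-1}\cdots A_0$.

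We use the following standard facts \cite{Ve,Zo,Vi,AGY}. The constants in them depend only on $\gamma_*$.
\begin{enumerate}
\item[(R1)] We have $q^k_\alpha\asymp Q_k$, $\lambda^k_\alpha\asymp1/Q_k$, $A_k(\alpha,\beta)\asymp Q_{k+1}/Q_k$ and $Q_{k+1}\ge2Q_k$.
\item[(R2)] At every level, $l_\alpha$ is the left endpoint of a floor of tower $\alpha$, and the first letters of the two orders are $\alpha_0$ and $\alpha_1$.
\item[(R3)] For almost every $T$, the sequence $(Q_k\lambda^k,A_k)$ is read along the forward orbit of a typical point of an invertible ergodic probability preserving system. The law of $Q_k\lambda^k$ is absolutely continuous, and $\log\|A_k^{\pm1}\|$ is integrable.
\item[(R4)] A \emph{$k$-cylinder} is a set of length vectors sharing the Rauzy path up to level $k$. The itineraries of all blocks of level at most $k$ are constant on it. The tower masses $\lambda^k_\alpha q^k_\alpha$ are affine coordinates in which it is a subsimplex, of volume at least $1/C$, of the standard simplex.
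\end{enumerate}
The hyperplanes $\{v:\langle v,\lambda^k\rangle=0\}$ are equivariant under $A_k$. By Forni \cite{Fo} and Avila--Viana \cite{AV}, the positive Lyapunov exponents on them, measured as powers of $Q_k$, are $\theta_2,\dots,\theta_g$. They are simple and smaller than $1$.

We record two consequences. By (R1), the stochastic matrices $A_k(\alpha,\beta)q_\beta^k/q^{k+1}_\alpha$ have entries bounded below. Hence there is $\vartheta\in[\frac12,1)$ such that
\begin{equation}\label{eq:doeblin}
\text{each of these matrices contracts the oscillation of vectors by the factor }\vartheta .
\end{equation}
By (R3), $k^{-1}\log Q_k$ has a finite positive limit. Truncating $\log(Q_{k+1}/Q_k)$ in the ergodic theorem also gives, for each $\vep>0$, a $\delta>0$ such that for every $K\geq 1$ and all large $n$,
\begin{equation}\label{eq:UI}
E\subset\{0,\dots,n-1\},\quad\#E\le\delta n\quad\Longrightarrow\quad\sum_{k\in E}\log\frac{Q_{k+K}}{Q_k}\le\vep Kn .
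\end{equation}

The set $\cT$ consists of the IETs which satisfy Lemma \ref{lem:few} below and are typical for the countably many applications of the Birkhoff and Oseledets theorems that we make to the system in (R3). None of these conditions involves $\vp$.

\subsection{From extensions to special flows}
We treat maps and flows together. Call a pair $r,\vp\in\Log(T)$ \emph{admissible} if $\inf r>0$, if $\vp$ has zero mean and non-trivial singularities, and if $r$ is symmetric or $\vp$ is asymmetric. Let $X$ be the quotient of $I\times\R^2$, with Lebesgue measure, by
\[
(x,\tau,t)\mapsto(Tx,\ \tau-r(x),\ t+\vp(x)).
\]
We identify $X$ with the fundamental domain $\{0\le\tau<r(x)\}$. The translations of $\tau$ and of $t$ define commuting flows $\Phi_s$ and $V_s$ on $X$.

\begin{theorem}\label{thm:special}
Let $(r,\vp)$ and $(\tilde r,\tilde\vp)$ be admissible pairs over $T,\tilde T\in\cT$. Then $T_\vp$, and hence $\Phi$, is ergodic. If $\vp$ satisfies \eqref{star}, then every ergodic joining of $\Phi$ and $\tilde\Phi$ is invariant under the flow $V_s\times(V_{cs}\circ\tilde\Phi_{as})$ for some $a\in\R$ and $c\ne0$.
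\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:flows}]
On a transversal with endpoints on separatrices, a typical flow induces an IET in $\cT$. The return time $r$ and the cocycle $\vp(x)=\int_0^{r(x)}f(\phi_sx)\,ds$ have symmetric logarithmic singularities, and those of $\vp$ are non-trivial \cite[\S2.2]{BTU}.

We check the bound on $g'_\vp$ and $g_r'$. In Morse coordinates, a passage near a saddle at transverse distance $h$ from a separatrix contributes $\int_h^1F(y,h/y)\,dy/y$ with $F$ smooth. Write $F(y,z)=F(y,0)+F(0,z)-F(0,0)+yzG(y,z)$ with $G$ smooth. The integral is then $-F(0,0)\log h$ plus a function whose derivative is $O(|\log h|)$.

Finally, $(x,\tau,t)\mapsto\Phi^f_\tau(x,t)$ identifies $X$ with $M\times\R$ and respects both flows. So Theorem \ref{thm:special} applies.
\end{proof}

\begin{remark}\label{rk:a}
If $1+bf>0$, dividing the generator of $\Phi^f$ by $1+bf$ gives another extension of a locally Hamiltonian flow, with data $(r+b\vp,\vp)$. The map $(x,\tau,t)\mapsto(x,\tau-bt,t)$ is an isomorphism between the two extensions, and it has $a=-b$.
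\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $r=\tilde r=1$ and apply Theorem \ref{thm:special} to the suspension of $\nu$. Since the suspension is carried by $\{\tau=\tilde\tau\}$, we have $a=0$. In the coordinates $(x,\tilde x,y,t)$, where $y=\tilde t-ct$, we therefore have $\nu=\nu_0\times dt$. The measure $\nu_0$ is finite, because the first marginal of $\nu$ is a multiple of $m$. It is invariant and ergodic for
\[
(x,\tilde x,y)\mapsto\big(Tx,\ \tilde T\tilde x,\ y+\tilde\vp(\tilde x)-c\vp(x)\big).
\]
Its projection $\rho$ to $I^2$ has absolutely continuous invariant marginals, so it is an ergodic joining. Let $u(x,\tilde x)$ be the least median of the conditional law of $y$. Then \eqref{eq:coh} holds, so $y-u$ is invariant. It is therefore constant, and the constant is $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
(1) The graph of $\Psi$ carries an ergodic joining. Hence $\Psi\circ V_s=V_{cs}\circ\Psi$ a.e.\ for every $s$, and Fubini's theorem gives the stated form.

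(2) By Chaika's theorem \cite{Ch}, any ergodic transformation is disjoint from almost every IET. Let $\tilde T$ be disjoint from $T$, and suppose that the skew-products have a joining. Since they are conservative and ergodic, almost every ergodic component of this joining is again a joining. So \eqref{eq:coh} holds with $\rho$ the product measure, and $S_n\tilde\vp(\tilde x)-cS_n\vp(x)$ is tight.

By independence, $S_n\vp-b_n$ is tight for some constants $b_n$. The cocycle identity shows that $b_{n+n'}-b_n-b_{n'}$ is bounded, and the ergodic theorem gives $b_n/n\to0$. Hence $(b_n)$ is bounded and $S_n\vp$ is tight. This is impossible for an ergodic $T_\vp$, whose orbits visit each set of finite measure with zero frequency.
\end{proof}

\section{Construction of the good scales}
In this section $T\in\cT$. Unless stated otherwise, constants may depend on $T$ and on the cocycles.

\subsection{Estimates of Birkhoff sums}
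For $h\in L^1(I)$, let $v_k(h)\in\R^d$ be the vector whose entry $\alpha$ is the integral of $h$ over tower $\alpha$ of level $k$, divided by $\lambda^k_\alpha$. The floors of a tower are disjoint intervals, so
\begin{equation}\label{eq:block}
\Big|\sum_{y\in B}h(y)-v_k(h)_\alpha\Big|\le\Var h\qquad\text{for every $k$-block $B$ of type $\alpha$.}
\end{equation}

\begin{lemma}[Koksma-type bounds]
For $k_1\le k_2\le k$ and $|n|\le Q_k$,
\begin{align}
\big|S_n|h|\big|&\le C\big(Q_k\|h\|_1+\Var h\big),\label{eq:K1}\\
\Big|S_nh-n\int h\Big|&\le C\Big(\frac{Q_k}{Q_{k_1}}\Var h+\big(\vartheta^{k_2-k_1}Q_k+Q_{k_2}\big)\|h\|_1\Big).\label{eq:K2}
\end{align}
\end{lemma}
\begin{proof}
The orbit segment is covered by boundedly many $k$-blocks, which gives \eqref{eq:K1}. For \eqref{eq:K2}, cut it into $k_2$-blocks and two end pieces, and bound the ends by \eqref{eq:K1} at level $k_2$. On the complete blocks, replace $h$ by the function $\bar h$ equal on each tower of level $k_1$ to the mean of $h$ there. By \eqref{eq:block}, this costs $\Var h$ per $k_1$-block. Now $|\bar h|\le C\|h\|_1$. By \eqref{eq:doeblin}, the averages of $\bar h$ over $k_2$-blocks differ from one another, and hence from $\int h$, by at most $C\vartheta^{k_2-k_1}\|h\|_1$.
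\end{proof}

For a step function $\chi$, put $R_k=\|v_k(\chi)\|_\infty$. Let $O_k$ be the largest absolute value of a sum of $\chi$ over a subsegment of a $k$-block.

\begin{lemma}[Deviations]\label{lem:dev}
Let $\vp\in\Log(T)$ have zero mean.
\begin{enumerate}
\item There is a zero-mean step function $\chi_\vp$, linear in $\vp$, with $\theta(\vp-\chi_\vp)=0$.
\item We have $\theta(\vp)\in\{\theta_2,\dots,\theta_g,0\}$. If $g\ge2$, the cocycles with $\theta(\vp)<\theta_2$ form a hyperplane.
\item If $\theta(\vp)=\theta_2>0$, there are a letter $\alpha$ and $b\ne0$ such that $\chi=1_{I_\alpha}-\lambda_\alpha$ satisfies $\theta(\vp-b\chi)\le\theta_3$ and $R_k=Q_k^{\theta_2+o(1)}$. The upper density of $\{k:O_k>MR_k\}$ tends to $0$ as $M\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\vp^{[N]}$ be obtained from $\vp$ by replacing each $\log y$ by $\log\max(y,1/N)$. Then $\Var\vp^{[N]}\le C\log N$ and $\|\vp-\vp^{[N]}\|_1\le C/N$. Taking $N=Q_{k+1}$ in \eqref{eq:block}, we see that
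\[
e_k=v_{k+1}(\vp)-A_kv_k(\vp)\quad\text{satisfies}\quad\|e_k\|\le C\|A_k\|\log Q_{k+1}=e^{o(k)} .
\]
All these vectors lie in the zero-mean hyperplanes. Let $P^u$ be the Oseledets projection onto the positive exponents, whose norm at level $k$ is $e^{o(k)}$. The series
\[
v=P^uv_0(\vp)+\sum_{k\ge0}(A^{(k+1)})^{-1}P^ue_k
\]
converges geometrically. The unstable component of $v_k(\vp)-A^{(k)}v$ is, up to sign, the image under $A^{(k)}$ of the tail of this series. The other component is a sum of $k+1$ subexponential vectors transported by a cocycle with no positive exponent. Both are $e^{o(k)}$. On step functions $v_0$ is an invertible linear map and $v_k=A^{(k)}v_0$. Define $\chi_\vp$ by $v_0(\chi_\vp)=v$, and put $\psi=\vp-\chi_\vp$. Then $\|v_k(\psi)\|\le e^{o(k)}$.

An orbit segment of length at most $N$ splits into boundedly many points and at most $C\|A_k\|$ blocks of each level $k$ with $Q_k\le CN$. For $x$ outside a set of measure $O(1/N)$, we have $\psi=\psi^{[N^2]}$ at $T^nx$ for all $|n|\le N$. Applying \eqref{eq:block} to each block proves (1).

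The same splitting shows that $\theta(\chi)$, for a zero-mean step function $\chi$, is at most the positive part of the Lyapunov exponent of $v_0(\chi)$. Equality holds, because every segment of length $CQ_{k+1}$ contains $k$-blocks of all types. This proves (2). The functions $1_{I_\alpha}-\lambda_\alpha$ span the zero-mean step functions and $\theta_2$ is simple, which gives the first sentence of (3).

Finally, $R_k\asymp\|A^{(k)}w\|$, where $w$ spans the Oseledets line of $\theta_2$. Hence
\[
\frac{O_k}{R_k}\le C+C\sum_{i<k}\|A_i\|\,\frac{\|A^{(i)}w\|}{\|A^{(k)}w\|}.
\]
When extended over all integers $i<k$, the sum is a stationary sequence in $k$. It is almost surely finite because $\theta_2>0$. The ergodic theorem completes the proof.
\end{proof}

\begin{remark}\label{rk:star}
By (2), condition \eqref{star} always holds for $g\le2$. In genus three, $1+\theta_2+\theta_3\le2$ in every component of every stratum (see the table in \cite[\S5]{CM}). So $\theta_3<\frac12$, and \eqref{star} again always holds.

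If $T$ is symmetric and $\mathcal I(x)=1-x$, then $S_{-n}\vp\circ\mathcal I=S_n\vp$ for $\vp$ odd on each interval \cite{BTU}, while $S_{-n}\chi\circ\mathcal I=-S_n\chi$ for step functions. With $\psi=\vp-\chi_\vp$ we get $2S_n\vp=S_n\psi+S_{-n}\psi\circ\mathcal I$. Thus odd cocycles have $\theta(\vp)=0$.
\end{remark}

\subsection{Shearing at most scales}\label{sec:shear}
Put $w_j=2^j$ if $\vp$ is symmetric, and $w_j=2^{j+\lfloor\log_2j\rfloor}$ otherwise. This is the typical size of $S_n\vp'$ for $n$ of order $2^j$.

\begin{proposition}[Non-degenerate shearing]\label{prop:shear}
Let $(r,\vp)$ be admissible, $L\ge1$ and $\vep>0$. There are $a,C>0$, an integer $D$, and Borel sets $G_j\subset I$ with
\[
\limsup_{J\to\infty}\frac1J\sum_{j\le J}\Leb(I\setminus G_j)\le\vep,
\]
such that the following hold for $x\in G_j$ and $2^{j-L}\le|n|\le2^{j+L}$.
\begin{enumerate}
\item The interval $[x-a/w_j,\,x+a/w_j]$ lies in $I$. On it, $T^n$ is a translation and $|S_nr'|+|S_n\vp'|\le Cw_j$.
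\item Any sequence of functions $\xi\mapsto S_n\vp(x+\xi/w_j)-S_n\vp(x)$ with $j\to\infty$ has a subsequence converging uniformly on $[-a,a]$ to a function with at most $D$ zeros.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Choice of $G_j$.} Let $k$ be the first level with $Q_k\ge2^{j+L}$. By (R1), there are constants $k_0$ and $k_*=k_*(L)>k_0$ such that, with $i=k-k_*$:
\begin{itemize}
\item every floor of level $i$ is longer than $2/Q_{i+k_0}$;
\item every segment of length $2^{j-L}$ contains an $(i+k_0+1)$-block and the point following it.
\end{itemize}
Put $\Lambda_k=\sum_{0\le p<k}\vartheta^{(k-p)/3}\log(Q_{p+1}/Q_p)$. This sequence has bounded Ces\`aro means. Call $j$ \emph{regular} if $i\ge0$, $Q_k\le MQ_i$, $\Lambda_k\le M$, and
\begin{equation}\label{eq:forms}
|P(\lambda^i)|\ge\eta/Q_i
\end{equation}
for every non-zero integer linear form $P$ with coefficients bounded by $M^2$. By (R3) and \eqref{eq:UI}, the irregular $j$ have upper density less than $\vep/2$ if $M$ is large and $\eta$ is then small. For irregular $j$ let $G_j=\emptyset$. For regular $j$ let
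\[
G_j=\{x:\ \mathsf d(T^px)\ge2a\,2^{-j}\text{ for all }|p|\le2^{j+L}\},
\]
where $a$ is so small that $\Leb(G_j)>1-\vep/2$. From now on $j$ is regular, so $Q_i\asymp Q_k\asymp2^j$. Clearly $T^n$ is a translation on $\{y:|y-x|\le a2^{-j}\}$.

\smallskip\noindent\emph{Size of the derivative.} Let $|y-x|\le a2^{-j}$. The orbit segment of $y$ stays in $\{\mathsf d\ge a2^{-j}\}$. We first claim that, uniformly,
\begin{equation}\label{eq:g}
S_ng_\vp'(y)=n\int g'_\vp+o(2^j).
\end{equation}
On $\{\mathsf d>\delta\}$, the function $g_\vp'$ is a uniform limit of functions of bounded variation, to which \eqref{eq:K2} applies. The remaining terms contribute at most $C(2^j\sqrt\delta+2^{j/2})$, by \eqref{eq:K1} applied to $\mathsf d^{-1/2}1_{\{a2^{-j}\le\mathsf d\le\delta\}}$. This proves the claim.

For $0\le p<k$, let $h_p$ be the restriction of $\vp'-g'_\vp$ to $\{1/Q_{p+1}\le\mathsf d<1/Q_p\}$, omitting the upper bound when $p=0$. Then
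\[
\Var h_p\le CQ_{p+1},\qquad\|h_p\|_1\le C\log(Q_{p+1}/Q_p).
\]
Let $e=\lfloor(k-p-1)/3\rfloor$, and apply \eqref{eq:K2} with $k_1=p+1+e$ and $k_2=p+1+2e$. The error is at most $CQ_k\vartheta^{(k-p)/3}\log(Q_{p+1}/Q_p)$, so the errors add up to at most $CQ_k\Lambda_k$. By \eqref{eq:K1} there are boundedly many visits to $\{\mathsf d<1/Q_k\}$, and each contributes $O(2^j)$. Since $\sum_p\int h_p=\mathrm{as}(\vp)\log Q_k+O(1)$, we obtain
\begin{equation}\label{eq:der}
S_n\vp'(y)=\mathrm{as}(\vp)\,n\log Q_k+O(2^j).
\end{equation}
The same estimate holds for $r$, and (1) follows from admissibility. If $\vp$ is asymmetric, then \eqref{eq:der} shows that the limits in (2) are non-zero linear functions. It remains to prove (2) for symmetric $\vp$.

\smallskip\noindent\emph{A pole that does not cancel.} Consider the rational function which, for real $|\xi|\le a$, is given by
\[
U(\xi)=2^{-j}S_n(\vp'-g_\vp')(x+2^{-j}\xi).
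\]
Each point $y\in I_\beta$ of the orbit segment of $x$ contributes simple poles at $-2^j(y-l_\beta)\le-2a$ and at $2^j(r_\beta-y)\ge2a$. Their residues are $C_\beta^+$ and $C_\beta^-$, multiplied by the sign of $n$. By \eqref{eq:K1}, boundedly many of these contributions fall in each unit interval.

Choose $\alpha\notin\{\alpha_0,\alpha_1\}$ with $C^+_\alpha\ne0$ if there is one, and $\alpha=\alpha_1$ otherwise. The segment passes through every floor of level $i+k_0$. By (R2), it therefore contains a point $y_*$, other than its last point, lying at most $1/Q_{i+k_0}$ to the right of $l_\alpha$.

Take any two points $y$ and $y'$ of the segment, in this order, which lie at most $2/Q_{i+k_0}$ to the right of $l_\beta$ and $l_{\beta'}$ respectively. By (R2) they belong to distinct $i$-blocks, of types $\beta$ and $\beta'$. Let $p_\gamma\ge0$ count the $i$-blocks of type $\gamma$ strictly between these two. Write $L^0_\gamma(v)$ and $L^1_\gamma(v)$ for the sums of the entries of $v$ over the letters preceding $\gamma$ in the two orders at level $i$. Then
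\[
(y'-l_{\beta'})-(y-l_\beta)=P(\lambda^i),\qquad P=\sum_\gamma p_\gamma(L^1_\gamma-L^0_\gamma)+L^1_\beta-L^0_{\beta'} .
\]
For $M$ large, the coefficients of $P$ are bounded by $M^2$.

Evaluate $P$ at the vector $v_\gamma=\pi_1(\gamma)-\pi_0(\gamma)$, formed with the permutation at level $i$. By irreducibility, $L^0_\gamma(v)>0$ unless $\gamma=\alpha_0$, and $L^1_\gamma(v)<0$ unless $\gamma=\alpha_1$. So $P$ is the zero form only if all $p_\gamma$ vanish, $\beta=\alpha_1$ and $\beta'=\alpha_0$. In that case $y'=Ty$. In all other cases \eqref{eq:forms} applies.

It follows that $y_*$ produces a pole of $U$ at bounded distance from $0$, and at distance bounded below from all other poles. Its residue is $\pm C_\alpha^+$ if $\alpha\ne\alpha_1$, and $\pm(C^+_{\alpha_0}+C^+_{\alpha_1})$ if $\alpha=\alpha_1$. By non-triviality, it is not zero.

\smallskip\noindent\emph{Passage to the limit.} Take a sequence with $j\to\infty$. Along a subsequence, the sets of poles converge to a discrete subset of $\R\setminus(-2a,2a)$. Away from this set, $U'$ is locally uniformly bounded in $\mathbb C$, and $U(0)$ is bounded by \eqref{eq:g} and \eqref{eq:der}. So a further subsequence converges to a meromorphic function. Integrating around the isolated pole found above shows that the limit is not constant.

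Together with \eqref{eq:g}, this shows that the derivatives of the functions in (2) have uniformly convergent subsequences. All their limits extend to non-constant holomorphic functions on the disc $|\xi|<2a$, with common local bounds. The set of these limits is closed, hence compact by Montel's theorem. By Hurwitz's theorem, the number of their zeros in $[-a,a]$ is uniformly bounded. Rolle's theorem now gives (2).
\end{proof}

\subsection{Density of return scales}\label{sec:returns}
Let $Y=I\times[0,1)$. For $p\in Y$, let $\ell(p,N)$ be the number of $n\in[-N,N)$ with $T_\vp^np\in Y$.

\begin{definition}[Density of return scales]
\[
\ret(\vp)=\sup_L\ \limsup_{J\to\infty}\frac1J\sum_{j\le J}m\big\{p\in Y:\ \ell(p,2^{j+L})\ge2\,\ell(p,2^{j-L})\big\}.
\]
\end{definition}

\begin{proposition}\label{prop:ret}
Every zero-mean $\vp\in\Log(T)$ has $\ret(\vp)\ge1-\theta(\vp)>0$. If $\theta(\vp)=\theta_2$, then $\ret(\vp)=1$. In particular, \eqref{star} implies $\ret(\vp)>\frac12$.
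\end{proposition}

We first prove the transversality estimate. Fix a letter $\alpha$, put $\chi=1_{I_\alpha}-\lambda_\alpha$, and let $f^k_\beta$ be the frequency of visits to $I_\alpha$ in a $k$-block of type $\beta$. Let $\delta_k=\max_\beta f^k_\beta-\min_\beta f_\beta^k$. We have $v_k(\chi)_\beta=q^k_\beta(f^k_\beta-\lambda_\alpha)$, and $\lambda_\alpha$ is the average of the $f^k_\beta$ weighted by the tower masses. With \eqref{eq:doeblin}, this gives
\begin{equation}\label{eq:delta}
\delta_k\asymp R_k/Q_k>0,\qquad\delta_{k+1}\le\vartheta\delta_k .
\end{equation}
Given $K$, consider the $k$-blocks which make up the $(k+K)$-block through $x$. Let $\sigma_k(x)$ count those for which the sum of $\chi$, between their starting point and the starting point of the $k$-block through $x$, has absolute value at most $KQ_k\delta_k$.

\begin{lemma}[Few coincidences]\label{lem:few}
For almost every $T$, every $\alpha$ and all large $K$,
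\[
\liminf_{n\to\infty}\frac1n\sum_{k<n}\log\Big(1+\frac{\delta_{k+K}}{\delta_k}\int_I\sigma_k\Big)\le C\log K .
\]
\end{lemma}
\begin{proof}
In this proof the constants depend only on $\gamma_*$. Let $\lambda$ be uniformly distributed in a $(k+K)$-cylinder. On the cylinder, $\delta_k$ and $\delta_{k+K}$ are constant, while $Q_k$ and $Q_{k+K}$ vary by bounded factors. By (R4), the density of $\lambda_\alpha$ is at most $C/\delta_{k+K}$.

Take two $k$-blocks that are $i\ge1$ places apart in a $(k+K)$-block. The sum of $\chi$ between their starting points is $n_1-\lambda_\alpha n_2$, where the integers $n_1$ and $n_2\ge iQ_k/C$ are constant on the cylinder. So this sum is at most $KQ_k\delta_k$ in absolute value with probability at most $CK\delta_k/(i\,\delta_{k+K})$.

There are at most $CQ_{k+K}/Q_k$ places, and each corresponds to a set of $x$ of measure at most $CQ_k/Q_{k+K}$. Summing over pairs of places, we find that
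\[
Z_k=\frac{\delta_{k+K}\int_I\sigma_k}{K\,\delta_k\log(Q_{k+K}/Q_k)}
\]
has expectation at most $C$. By Fatou's lemma, so does $\liminf_nn^{-1}\sum_{k<n}Z_k$. By the Borel--Cantelli lemma, almost surely this lower limit is at most $K^2$ for all large $K$. The summand in the statement is at most
\[
\log K+\log(1+Z_k)+\log\big(1+\log(Q_{k+K}/Q_k)\big),
\]
and the averages of $\log(Q_{k+K}/Q_k)$ are $O(K)$. Concavity of the logarithm finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ret}]
Write $\theta=\theta(\vp)$, and lift blocks to orbit segments of $T_\vp$. For $p\in Y$, let $\ell_k(p)\geq 1$ be the number of points of $Y$ in the $k$-block through $p$.

\smallskip\noindent\emph{Total number of returns.} Let $E$ be the set of $p\in Y$ such that $\ell_k(p)\le Q_k^{1-\theta-2\vep}$ and the $k$-block through $p$ stays in $\{|t|\le Q_k^{\theta+\vep}\}$. The union of these blocks has measure at least $m(E)Q_k^{\theta+2\vep}/C$ and at most $2Q_k^{\theta+\vep}$. So $m(E)\to0$, and the definition of $\theta$ gives
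\begin{equation}\label{eq:total}
\int_Y\log\ell_k\,dm\ge(1-\theta-o(1))\log Q_k .
\end{equation}

\noindent\emph{Returns gained in $K$ levels.} Fix $K$ and put $\Delta_k=\{p\in Y:\ell_{k+K}\ge2\ell_k\}$. Let $s_k(p)$ be the number of $k$-blocks that meet $Y$ inside the $(k+K)$-block through $p$. The average of $\ell_{k+K}/(s_k\ell_k)$ over the points of $Y$ in any one $(k+K)$-block equals $1$. Since $m$ is invariant, the integral of this function over $Y$ equals $1$. Therefore
\[
\int_Y\log\frac{\ell_{k+K}}{\ell_k}\,dm\le\int_{\Delta_k}\log s_k\,dm+1+\log2 .
\]
Summing over $k$ and using \eqref{eq:total}, we get
\begin{equation}\label{eq:sum}
(1-\theta-o(1))\,K\log Q_n\le\sum_{k<n}\int_{\Delta_k}\log s_k\,dm+2n .
\end{equation}

\noindent\emph{From levels to scales.} We claim that
\begin{equation}\label{eq:conv}
\ret(\vp)\ge\limsup_{n\to\infty}\frac1{K\log Q_n}\sum_{k<n}m(\Delta_k)\log\frac{Q_{k+K}}{Q_k}-\frac1K .
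\end{equation}
Discard the $k$ with $Q_{k+K}>MQ_k$, and the points whose $k$-block does not cover the time interval $[-Q_k/M,Q_k/M]$. By \eqref{eq:UI} and (R1), the loss tends to $0$ as $M\to\infty$. For a suitable $L=L(M)$, every remaining $p\in\Delta_k$ satisfies
\[
\ell(p,2^{j+L})\ge\ell_{k+K}(p)\ge2\ell_k(p)\ge2\ell(p,2^{j-L})\qquad\text{whenever }Q_k\le2^j<Q_{k+K}.
\]
There are at least $(1-1/K)\log_2(Q_{k+K}/Q_k)$ such $j$, and each $j$ arises from at most $K$ values of $k$. This proves \eqref{eq:conv}.

Now insert the trivial bound $s_k\le CQ_{k+K}/Q_k$ in \eqref{eq:sum}. Then \eqref{eq:conv} gives $\ret(\vp)\ge1-\theta-O(1/K)$, and the first assertion follows. It also settles the second when $\theta_2=0$.

\smallskip\noindent\emph{The top exponent.} Let $\theta=\theta_2>0$, and take $\chi$ from Lemma \ref{lem:dev}(3). Call $k$ \emph{bad} if $3O_k>KQ_k\delta_k$. By \eqref{eq:delta} and Lemma \ref{lem:dev}, the upper density of bad $k$ tends to $0$ as $K\to\infty$.

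Suppose that $k$ is not bad. The sum of $\vp$ between two visits to $Y$ is less than $1$ in absolute value. Recall that $\theta(\vp-b\chi)<\theta_2$. So, for $p=(x,t)$ outside a set of measure $o(1)$, the sum of $\chi$ between two visits to $Y$ in the $(k+K)$-block through $p$ is $o(R_k)$. Moving to the starting points of the corresponding $k$-blocks changes this sum by at most $2O_k$. Hence $s_k(p)\le\sigma_k(x)$.

For bad $k$ and for exceptional $p$, use the trivial bound on $s_k$. By \eqref{eq:UI}, Jensen's inequality and Lemma \ref{lem:few}, there are arbitrarily large $n$ with
\[
\sum_{k<n}\int_{\Delta_k}\log s_k\,dm\le\sum_{k<n}m(\Delta_k)\log\frac{\delta_k}{\delta_{k+K}}+\vep_KKn,
\]
where $\vep_K\to0$ as $K\to\infty$. On the other hand, $\delta_k=Q_k^{\theta_2-1+o(1)}$. So the left side of \eqref{eq:sum} equals $\sum_{k<n}\log(\delta_k/\delta_{k+K})+o(n)$. Each term of this last sum is at least $K\log(1/\vartheta)$. Subtracting, we find that for these $n$
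\[
\frac1n\sum_{k<n}\big(1-m(\Delta_k)\big)\le C\Big(\vep_K+\frac1K\Big)+o(1).
\]
Letting $K\to\infty$ in \eqref{eq:conv} and using \eqref{eq:UI} gives $\ret(\vp)=1$.
\end{proof}

\section{Final arguments}
We now prove Theorem \ref{thm:special}. Let $\nu$ be an ergodic joining of $\Phi$ and $\tilde\Phi$. Its existence forces both flows to be ergodic. It is conservative because $\Phi$ is. The unconditional ergodicity of $T_\vp$ is proved at the end.

\subsection{The stabilizer of a joining}
The lift of $\nu$ to $(I\times\R^2)^2$ is invariant under simultaneous translation of $\tau$ and $\tilde\tau$. So it has the form $d\tau\times\hat\nu$, where $\hat\nu$ is a measure on $I^2\times\R^3$ with coordinates
\[
z=(x,\tilde x),\qquad v=(\tilde\tau-\tau,\ t,\ \tilde t\,).
\]
For $\gamma=(n,\tilde n)\in\Z^2$, put $\gamma z=(T^nx,\tilde T^{\tilde n}\tilde x)$ and
\[
\kappa(\gamma,z)=\big(S_nr(x)-S_{\tilde n}\tilde r(\tilde x),\ S_n\vp(x),\ S_{\tilde n}\tilde\vp(\tilde x)\big).
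\]
The measure $\hat\nu$ is invariant and ergodic for the $\Z^2$-action $(z,v)\mapsto(\gamma z,v+\kappa(\gamma,z))$.

Let $r_0=\min(\inf r,\inf\tilde r)$. For $R\ge1$, the set $\{0\le\tau<r_0,\ |v|\le R\}$ projects at most $CR$-to-one into $\{\tau<r_0,\ |t|\le R\}\times\tilde X$, whose $\nu$-measure is $O(R)$. So $\hat\nu\{|v|\le R\}\le CR^2$, and $e^{-|v|}\hat\nu$ is finite. Let $\mu$ be its projection to $I^2$. This measure is ergodic and quasi-invariant, with
\begin{equation}\label{eq:qi}
\mu(\gamma E)\le\exp\Big(\sup_{z\in E}|\kappa(\gamma,z)|\Big)\,\mu(E).
\end{equation}

Let $F(z)$ be the conditional probability measure of $e^{-|v|}\hat\nu$ on the fibre $\R^3$ over $z$. Let $h\in\R^3$ act on probability measures as follows: multiply by $e^{|v|}$, translate by $h$, multiply by $e^{-|v|}$, and normalize. This action is jointly continuous for the weak topology. Uniqueness of disintegration gives
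\begin{equation}\label{eq:equiv}
F(\gamma z)=\kappa(\gamma,z)\cdot F(z).
\end{equation}
The stabilizer of $F(z)$ is thus an invariant Borel function of $z$. So it is almost everywhere equal to a fixed closed subgroup $H\subset\R^3$.

\begin{lemma}\label{lem:line}
If $H$ is not discrete, then $\nu$ has the invariance stated in Theorem \ref{thm:special}.
\end{lemma}
\begin{proof}
Let $(a,b,c)\in H$. The translate of $\hat\nu$ by this vector is invariant and equivalent to $\hat\nu$, hence proportional to it. So $V_b\times(V_c\circ\tilde\Phi_a)$ multiplies $\nu$ by a constant. The first marginal shows that this constant is $1$. Being closed and not discrete, $H$ contains a line $\R(a,b,c)$. It remains to show that $b\ne0$ and $c\ne0$.

No flow $V_{c's}\circ\Phi_{a's}$ with $(a',c')\ne0$ preserves a finite non-zero absolutely continuous measure on $X$. For $c'=0$, this is because $\Phi$ is ergodic for an infinite measure. For $c'\ne0$, the $t$-coordinate along almost every orbit is $c's+o(s)$, which is incompatible with Poincar\'e recurrence. The same holds on $\tilde X$.

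If $b=0$, restrict $\nu$ to $E\times\tilde X$, where $E$ has finite positive measure, and project to $\tilde X$. This produces a measure of the kind just excluded. If $c=0$, then $\nu$ is invariant under $(V_{bs}\circ\Phi_{-as})\times\mathrm{id}$, and the same argument applies with the factors exchanged.
\end{proof}

\subsection{Concentration at return scales}
Suppose from now on that $H$ is discrete. Choose $\vep_0\in(0,1)$ such that $H$ has no non-zero element of norm at most $\vep_0$. Let $Y^*=\{\tau<r_0,\ 0\le t<1\}\times\tilde X$, and normalize $\nu$ so that $\nu(Y^*)=1$. Let $\bar\nu\ll\mu$ be the projection of $\nu|_{Y^*}$ to $I^2$. Its first marginal is $\Leb$, and its second is absolutely continuous.

Let $B_j(z)$ be the closed rectangle with centre $z$ and half-sides $1/w_j$ and $1/\tilde w_j$. These rectangles have the Besicovitch covering property. Indeed, if two of them contain a point and have their centres in the same quadrant about it, then the larger contains the centre of the smaller. Hence the density theorem for $\mu$ holds along them.

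By the theorems of Lusin and Egorov, there are sets $\cK_1\subset\cK\subset I^2$, of $\bar\nu$-measure as close to $1$ as we wish, with these properties:
\begin{itemize}
\item $\cK$ is compact, and $F$ is continuous and $d\bar\nu/d\mu$ is bounded on it;
\item for every $z\in\cK$, the stabilizer of $F(z)$ is $H$ and \eqref{eq:equiv} holds for all $\gamma$;
\item $\mu(B_j(z)\setminus\cK)/\mu(B_j(z))\to0$ uniformly in $z\in\cK_1$.
\end{itemize}
Given $L$ and $b$, take $G_j$, $\tilde G_j$ and a common bound $D$ from Proposition \ref{prop:shear}. Define $\Gamma_j$ as the set of $z\in\cK_1\cap(G_j\times\tilde G_j)$ for which some $\gamma=(n,\tilde n)$ satisfies
\[
2^{j-L}\le|n|,|\tilde n|\le2^{j+L},\qquad\gamma z\in\cK_1,\qquad|\kappa(\gamma,z)|\le b .
\]

\begin{lemma}[Many good returns]\label{lem:many}
For any $\vep>0$, these data can be chosen so that
\[
\limsup_{J\to\infty}\frac1J\sum_{j\le J}\bar\nu(\Gamma_j)\ge\ret(\vp)-4\vep .
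\]
\end{lemma}
\begin{proof}
Let $L_0$ attain the supremum defining $\ret(\vp)$ to within $\vep$. Let $E$ be the set of points of $Y^*$ with $z\in\cK_1$ and $|v|\le b/2$. Choose $\cK_1$ and $b$ so that $\nu(E)>1-\vep$.

Start at a point of $E$, and put $p=(x,t)$. Follow the flow while the first coordinate runs over $T^nx$, $-N\le n<N$. The time spent in $Y^*$ is $r_0\ell(p,N)$. By Hopf's ratio theorem, applied in both time directions, the time spent in $E$ is almost surely asymptotic to a positive multiple of $\ell(p,N)$.

So if $j$ is large and $\ell(p,2^{j+L_0})\ge2\ell(p,2^{j-L_0})$, the orbit visits $E$ over some point $\gamma z$ with $2^{j-L_0}\le|n|\le2^{j+L_0}$. Both points lie in $E$, so $\gamma z\in\cK_1$ and $|\kappa(\gamma,z)|\le b$. In particular $S_nr-S_{\tilde n}\tilde r$ is bounded. The ergodic theorem then gives $\tilde n/n\to\int r/\int\tilde r$, so $\tilde n$ lies in the required range for a suitable $L\ge L_0$.

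The marginals of $\bar\nu$ are absolutely continuous. So Proposition \ref{prop:shear} allows us to make the averaged $\bar\nu$-measures of $\{x\notin G_j\}$ and of $\{\tilde x\notin\tilde G_j\}$ each smaller than $\vep$.
\end{proof}

\begin{lemma}[No branching at good returns]\label{lem:conc}
There is $j_0$ with the following property. For every integer $h\ge1$, every $\eta>0$, all large $j$ and all $z\in\Gamma_j$, there are points $z_1,\dots,z_{D^2}$ with
\[
\mu\Big(B_{j+j_0}(z)\setminus\bigcup_iB_{j+j_0+h}(z_i)\Big)\le\eta\,\mu\big(B_{j+j_0}(z)\big).
\]
\end{lemma}
\begin{proof}
Let $z\in\Gamma_j$, let $\gamma$ be as in the definition of $\Gamma_j$, and put $B=B_{j+j_0}(z)$. By Proposition \ref{prop:shear}(1), we can fix $j_0$ so that $B$ lies in the product of the intervals given there, and $\kappa(\gamma,\cdot)$ varies by at most $\vep_0$ on $B$. Then $\gamma$ translates $B$ onto $B_{j+j_0}(\gamma z)$. By \eqref{eq:qi}, it distorts $\mu$ by a factor at most $e^{b+1}$. Since $z$ and $\gamma z$ lie in $\cK_1$,
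\begin{equation}\label{eq:dens}
\mu\{z'\in B:\ z'\notin\cK\text{ or }\gamma z'\notin\cK\}=o(\mu(B))\qquad(j\to\infty).
\end{equation}

Suppose that the lemma fails along a sequence of triples $(j,z,\gamma)$. Pass to a subsequence along which the rescaled functions of Proposition \ref{prop:shear}(2) converge, for both $\vp$ and $\tilde\vp$. There are at most $D^2$ pairs $(\xi,\tilde\xi)$ of zeros of the two limits. Take as $z_i$ the points $z+(\xi/w_j,\tilde\xi/\tilde w_j)$.

In the rescaled coordinates, the rectangles $B_{j+j_0+h}(z_i)$ contain fixed neighbourhoods of these pairs. So there is $\vep_1>0$ such that, for large $j$, every $z'\in B$ outside them satisfies
\begin{equation}\label{eq:shear}
\vep_1\le|\kappa(\gamma,z')-\kappa(\gamma,z)|\le\vep_0 .
\end{equation}
By assumption, such $z'$ have measure greater than $\eta\mu(B)$. By \eqref{eq:dens}, we can choose one with $z',\gamma z'\in\cK$.

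Along a further subsequence, $z$ and $z'$ tend to a common limit $\zeta\in\cK$, and $\gamma z$ and $\gamma z'$ tend to a common limit $\zeta'\in\cK$. We may also assume that $\kappa(\gamma,z)\to v_1$ and $\kappa(\gamma,z')\to v_2$. By \eqref{eq:equiv} and continuity,
\[
v_1\cdot F(\zeta)=F(\zeta')=v_2\cdot F(\zeta).
\]
So $v_2-v_1\in H$. By \eqref{eq:shear}, this contradicts the choice of $\vep_0$.
\end{proof}

\subsection{Counting scales}
\begin{proof}[Proof of Theorem \ref{thm:special}]
\emph{Joinings.} By Lemma \ref{lem:line}, it suffices to exclude that $H$ is discrete. Suppose that it is. By \eqref{star}, Proposition \ref{prop:ret} and Lemma \ref{lem:many}, we can fix the data, including $D$, so that
\[
\omega:=\limsup_{J\to\infty}\frac1J\sum_{j\le J}\bar\nu(\Gamma_j)>\frac12 .
\]
Let $\cP_j$ be the partition of $I^2$ into half-open rectangles with sides $1/w_j$ and $1/\tilde w_j$. These partitions are nested. Let $\mathsf H$ denote entropy in base $2$ with respect to $\bar\nu$. The first marginal of $\bar\nu$ is $\Leb$, so $\mathsf H(\cP_j)\ge j$. By telescoping, for every $h\geq 1$,
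\begin{equation}\label{eq:lower}
\liminf_{J\to\infty}\frac1J\sum_{j\le J}\mathsf H(\cP_{j+j_0+h}\mid\cP_{j+j_0})\ge h .
\end{equation}

In each atom of $\cP_{j+j_0}$ that meets $\Gamma_j$, choose a point $z\in\Gamma_j$. The atom lies in $B_{j+j_0}(z)$. Retain the part of the atom covered by the $D^2$ rectangles of Lemma \ref{lem:conc}, and let $\Omega_j$ be the union of the retained parts. The chosen rectangles $B_{j+j_0}(z)$ overlap at most $9$ times, and $d\bar\nu/d\mu$ is bounded on $\Gamma_j$. Hence $\bar\nu(\Omega_j)\ge\bar\nu(\Gamma_j)-C\eta$ for large $j$.

For large $j$, an atom of $\cP_{j+j_0}$ contains at most $4^{h+1}$ atoms of $\cP_{j+j_0+h}$. At most $9D^2$ of them meet $\Omega_j$. Conditioning on whether a point lies in $\Omega_j$, we obtain
\[
\mathsf H(\cP_{j+j_0+h}\mid\cP_{j+j_0})\le1+\log_2(9D^2)+\big(1-\bar\nu(\Gamma_j)+C\eta\big)(2h+2).
\]
Average over $j$, let $\eta\to0$, and compare with \eqref{eq:lower}. This gives
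\[
h\le1+\log_2(9D^2)+(1-\omega)(2h+2).
\]
Since $\omega>\frac12$ and $D$ does not depend on $h$, the inequality is false for large $h$.

\smallskip\noindent\emph{Ergodicity.} Here \eqref{star} is not assumed. Let $Z$ be a $T_\vp$-invariant set, and put $F(x)=1_Z(x,\cdot)\in L^1_{\rm loc}(\R)$. Translations act continuously on this space, and $F(T^nx)$ is the translate of $F(x)$ by $S_n\vp(x)$. Since $T$ is ergodic, the stabilizer of $F(x)$ is almost everywhere a fixed closed subgroup $H\subset\R$.

Suppose that $H$ is discrete. The proofs of Lemmas \ref{lem:many} and \ref{lem:conc} apply with the second factor omitted, with $\mu=\bar\nu=\Leb$ and $\kappa(n,x)=S_n\vp(x)$. They do not use ergodicity of $T_\vp$, because conservativity already makes the limit in Hopf's theorem positive almost everywhere on $E$. As $\ret(\vp)>0$, the sets $\Gamma_j$ are non-empty for infinitely many $j$. So an interval is covered, up to a proportion $\eta$, by $D$ intervals of relative length at most $2^{-h}$. This is absurd for large $h$ and small $\eta$.

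Hence $H=\R$. The set $Z$ is then a union of fibres, and it is trivial because $T$ is ergodic.
\end{proof}

\end{document}
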